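\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{The}{Theorem}[section]
\newtheorem{Cor}[The]{Corollary}
\newtheorem{Pro}[The]{Proposition}
\newtheorem{Lem}[The]{Lemma}
\newtheorem{Def}[The]{Definition}
\newcommand{\pf}{\vspace{1ex}\noindent{\bf Proof.} }
\newcommand{\epf}{\hfill$\diamond$\vspace{1ex}}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\AAA}{\mathbb A}
\newcommand{\BB}{\mathbb B}
\newcommand{\bS}{\mathbf S}
\newcommand{\HH}{\mathcal H}
\newcommand{\s}{\mathfrak s}
\newcommand{\m}{\mathfrak m}
\newcommand{\SWF}{\mathit{SWF}}
\newcommand{\err}{\mathrm{err}}
\newcommand{\scal}{\mathrm{scal}}
\newcommand{\Pin}{\mathrm{Pin}(2)}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\title{Exact triangles and a surgery formula for Seiberg--Witten--Floer spectra}
\author{Claude}
\date{Autonomous unpublished manuscript}

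\begin{document}
\maketitle
\tableofcontents

\section{Introduction}

Let $K$ be a knot in a homology 3-sphere $Y$, with 1-surgery $Y_1$ and 0-surgery $Y_0$. In \cite{MW}, building on \cite{CMW}, Marcolli and Wang related the Seiberg--Witten--Floer complexes of these three manifolds by a distinguished triangle. Their method is to stretch the boundary torus of the knot complement, and to compare three lines in the plane of flat connections on that torus. For monopole Floer homology, the triangle has since been proved over $\Z/2$ by Kronheimer, Mrowka, Ozsv\'ath and Szab\'o \cite{KMOS}, over $\mathbb Q$ by Lin, Ruberman and Saveliev \cite{LRS}, over $\Z[i]$ by Freeman \cite{Fr}, and over $\Z$ by Qiu and Ye \cite{QY}.

These are statements about homology. For a rational homology sphere, Manolescu \cite{Ma1} defined a finite $S^1$-spectrum $\SWF(Y,\s)$, whose Borel homology is the monopole Floer homology \cite{LM}. For a spin structure it is a $\Pin$-spectrum \cite{Ma2}. In this paper we describe how the spectrum itself changes under surgery on a knot in a rational homology sphere $Y$.

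We first prove a surgery formula for every slope $\alpha$ whose surgery coefficient $\nu(\alpha)\in\mathbb Q$ is not zero (Theorem \ref{cone}). It is a cofibre sequence of finite $S^1$-spectra
\begin{align}
\SWF(Y_\alpha,\s)\to\bigvee_{i=1}^nA_i\xrightarrow{\,v-h\,}\bigvee_{i=1}^{n-1}B_i
&\qquad\text{if }\nu(\alpha)>0,\label{pos}\\
\bigvee_{i=1}^nA_i\xrightarrow{\,v-h\,}\bigvee_{i=0}^{n}B_i\to\SWF(Y_\alpha,\s)
&\qquad\text{if }\nu(\alpha)<0.\label{neg}
\end{align}
Up to complex suspension, each $B_i$ is a Floer spectrum of $Y$, and each $A_i$ is a Floer spectrum of $Y$ or of one large integral surgery. The same spectra and maps serve for all slopes in any given finite set. This is the analogue for spectra of the mapping cone formula of Ozsv\'ath and Szab\'o \cite{OS1}, \cite{OS2}. For a spin structure we also obtain a $\Pin$-equivariant sequence (Theorem \ref{pin}).

We then derive the surgery triangle. Its maps are not homogeneous, so we assemble all $\mathrm{Spin}^c$ structures and all complex suspensions into one spectrum $\bS(Y)$. For a framing $\lambda$ with $\nu(\lambda)>0$, the meridian $\mu$, and every $m\ge1$, we obtain a cofibre sequence of $S^1$-spectra
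\begin{equation}\label{tri}
\bS(Y_\lambda)\to\bS(Y_{\lambda+m\mu})\to\bS(Y)^{\vee m}\to\Sigma\,\bS(Y_\lambda).
\end{equation}
Theorem \ref{triangle} covers the other signs of $\nu(\lambda)$ as well. The case $m=1$ contains every surgery triad of rational homology spheres. Borel homology turns (\ref{tri}) into an exact triangle of integral monopole Floer groups, and every generalized homology theory gives an exact triangle too.

Two things are not proved here. We do not identify the maps with Bauer--Furuta maps of cobordisms. When a surgery has coefficient zero, as $Y_0$ does, the triangle holds with that term defined on the knot complement, and we do not identify it with a Floer spectrum of the closed manifold, such as those of \cite{KLS}.

Dai, Sasahira and Stoffregen \cite[\S3.6]{DSS} use a surgery exact sequence for the homology of Floer spectra. They attribute it to a preprint of Sasahira and Stoffregen on exact triangles of Floer spectra. We have not seen that preprint and use nothing from it. The case $m=1$ of (\ref{tri}) may overlap with it, and we claim no priority for that case. We know of no earlier source for (\ref{pos}), (\ref{neg}), their $\Pin$-equivariant form, or (\ref{tri}) with $m>1$.

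The proof returns to the picture of lines in \cite{CMW} and \cite{MW}, which goes back to Floer \cite{BD}. We use no moduli spaces and no gluing theorem. Instead we deform the flow and appeal to the invariance of the Conley index. The solid torus is replaced by a boundary condition with one angle for each Fourier mode of the spinor. An explicit choice of these angles keeps the Weitzenb\"ock formula positive while the holonomy along the meridian is slowed down, until it obeys an autonomous equation on an interval. The rest points of that equation give the $A_i$ and the $B_i$. In the last section a theta series converts the surgery formula into the triangle.

Several other ideas are borrowed. Cutting off the quadratic term on a neck is used by Bauer \cite{Ba}, and deforming transmission conditions by Br\"uning and Lesch \cite{BL}. Lines in a punctured plane describe the Heegaard Floer mapping cone in \cite{HRW}. The theta series is that of the Tate curve, cf.\ \cite{LP}. The shape of (\ref{tri}) for $m>1$ is taken from \cite{OS1}.

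\section{The knot complement and the Conley index}

We work in the $S^1$-equivariant stable homotopy category. A map of \emph{degree} $k$ is a map $X\to\Sigma^{k\C}X'$. We write $X\approx X'$ if there is an equivalence of some degree. The inclusion $S^0\subset S^\C$ gives a natural map $U$ of degree one. We disregard the rational complex suspension in the definition of $\SWF$. Thus $\SWF$ is defined up to $\approx$, and its fixed point spectrum is $S^0$.

\subsection{Flat connections on the torus}

Let $K$ be a knot in an oriented rational homology sphere $Y$, with exterior $M$ and meridian $\mu$. For a slope $\alpha\ne\mu$, let $\nu(\alpha)$ be the surgery coefficient measured from the rational longitude. The filling $Y_\alpha$ is a rational homology sphere exactly when $\nu(\alpha)\ne0$. For a framing $\lambda$ we have $\nu(\lambda+\mu)=\nu(\lambda)+1$.

Give $T^2=\partial M$ the flat metric of area $4\pi^2$ with oriented orthonormal coordinates $u_1,u_2$ in which $\mu=2\pi\partial_1$ and the rational longitude is parallel to $\partial_2$. Extend it to a metric on $M$ which is a product near the boundary. Put $M_T=M\cup(T^2\times[0,T])$, with coordinate $s$ on the neck. We write $z=x+iy$ for the form $x\,du_1+y\,du_2$. Fix a closed 1-form $e$ on $M$, extended by $du_1$ on the neck.

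We take Clifford multiplication $\rho$ to be Hermitian, with $\rho_1\rho_2=-i\rho_3$ in an oriented orthonormal frame. Define the 1-form $q(\phi)$ by $\la q(\phi),b\ra=\la\rho(b)\phi,\phi\ra$, so that $|q(\phi)|=|\phi|^2$. Adding $ib$ to a $\mathrm{Spin}^c$ connection with flat determinant gives the Dirac operator $D_b=D+\rho(b)$, and
\begin{equation}\label{weitz}
D_b^2=\nabla_b^*\nabla_b+\tfrac14\scal-\rho(*db).
\end{equation}

There are finitely many $\mathrm{Spin}^c$ structures on $M$, and we treat each separately. Choose a connection with flat determinant which is translation invariant on the neck. There a spinor has Fourier modes $\phi_p(s)\in\C^2$, indexed by the points $p=x_p+iy_p$ of an affine lattice $P$, and $D_z$ acts on $\phi_p$ as
\begin{equation}\label{mode}
-i\rho_3\partial_s+(x-x_p)\rho_1+(y-y_p)\rho_2 .
\end{equation}
After adding a multiple of $e$ to the connection, $P$ lies on the \emph{columns} $x\in\frac12+\Z$. It cuts each column into open intervals of length one, which we call \emph{gaps}.

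The connection $z$ extends flatly over a solid torus with meridian $\alpha$ when its holonomy along $\alpha$ is $-1$. This condition defines parallel lines, the \emph{$\alpha$-lines}, running midway between the rows of $P$ in their direction. The $\mu$-lines are the lines $x=j\in\Z$. For $\alpha\ne\mu$ the $\alpha$-lines have slope $\nu(\alpha)$. For a framing they pass through the midpoints of the gaps.

An $\alpha$-line $L$ determines a $\mathrm{Spin}^c$ structure $\s_L$ on $Y_\alpha$. A generator of $H^1(M,\Z)$ acts by a gauge transformation, as a translation $x\mapsto x+d$ with $d\in\Z_{>0}$. By Mayer--Vietoris, the $\alpha$-lines modulo this translation correspond bijectively to the extensions of the given structure to $Y_\alpha$.

Let $\Gamma$ be the set of gaps modulo translation, for all $\mathrm{Spin}^c$ structures on $M$ together. We write $\gamma+1$ for the gap just above $\gamma$. Taking the $\mu$-line on the left of a gap identifies $\Gamma/\Z$ with $\mathrm{Spin}^c(Y)$. If $Y$ is an integral homology sphere, then $\Gamma=\Z$, and a line of slope $p/q$ meets the gaps $\lfloor(i+pk)/q\rfloor$, $k\in\Z$, for some $i$.

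\subsection{Conley indices}

A \emph{system} is an equation $\dot\psi+\ell\psi+c(\psi)=0$ of the following kind. The Hilbert space $\HH$ is the sum of $\R^k$ and of closed subspaces of $L^2$ forms and spinors on compact 3-manifolds. The circle acts on the spinors. The operator $\ell$ is self-adjoint, with domain in $L^2_1$. It is the sum of zero on $\R^k$, an invertible operator on forms, and a complex linear operator on spinors. The map $c$ is equivariant from $\mathcal X=\HH\cap L^2_{3/4}$ to $\HH$, and Lipschitz on bounded sets. Since $L^2_{3/4}\subset L^4$, quadratic terms are allowed.

We also fix a box $Z\subset\R^k$. A \emph{trajectory} is a bounded solution $\R\to\mathcal X$ lying over $Z$. The system is \emph{isolated} if its trajectories are uniformly bounded and avoid $\partial Z$. In a \emph{family}, $c$ varies continuously, uniformly on bounded sets, and the spinor part of $\ell$ varies in the norm resolvent topology, with a uniform $L^2_1$ estimate. A family is isolated if these bounds are locally uniform.

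We use the following consequence of the spectral theorem. If $|\ell|\ge\eta>0$, the equation $\dot\psi+\ell\psi=r$ with $r$ bounded has a unique bounded solution, and for $\beta<1$
\begin{equation}\label{green}
\sup\|\psi\|\le2\eta^{-1}\sup\|r\|,\qquad
\sup\||\ell|^\beta\psi\|\le C_\beta(1+\eta^{-1})\sup\|r\| .
\end{equation}
Moreover $\dot\psi$ and $\ell\psi$ are locally $L^2$ in time. A kernel of $\ell$ can be moved into $c$. By interpolation, the domain of $|\ell|^\beta$ lies in $L^2_\beta$.

\begin{Lem}\label{index}
An isolated system has an index $I$, a finite spectrum defined up to $\approx$. The indices in an isolated family form a local system over the parameter space. An attractor--repeller decomposition over $Z$ gives a cofibre sequence, natural in families. The index of a product is the smash product, and that of an isolated linear system is a sphere. For the Seiberg--Witten flow of a rational homology sphere in Coulomb gauge, $I\approx\SWF$.
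\end{Lem}

\pf This is the construction of \cite{Ma1}. Let $\pi_\Lambda$ project onto the span $\HH_\Lambda$ of the eigenvectors with eigenvalues in $(-\Lambda,\Lambda)$. Let $\mathcal B$ be the part over $Z$ of a ball in $\mathcal X$ containing the trajectories in its interior. For large $\Lambda$, locally uniformly in a family, $\mathcal B\cap\HH_\Lambda$ is an isolating neighbourhood for $\dot\psi+\ell\psi+\pi_\Lambda c(\psi)=0$.

Indeed, otherwise there are solutions $\psi_n$ in $\mathcal B$ with $\psi_n(0)\in\partial\mathcal B$ and $\Lambda_n\to\infty$. By (\ref{green}), $|\ell|^{7/8}\psi_n$ is bounded, and then $(1+|\ell|)^{-1/8}\dot\psi_n$ is bounded. So a subsequence converges in $C^0_{loc}(\R,\mathcal X)$. Testing against the domain of the limiting operator shows that the limit is a trajectory. It meets $\partial\mathcal B$, a contradiction.

The same argument applies to the linear homotopy from $\pi_\Lambda c$ to $\pi_{\Lambda'}c$ on $\HH_{\Lambda'}$, for $\Lambda'>\Lambda$. At its initial end, the flow of the additional modes is linear and hyperbolic. Hence the Conley index, desuspended by the negative part of $\HH_\Lambda$, is independent of $\Lambda$. This is $I$. Its properties are those of the finite dimensional equivariant index \cite{Co}, \cite{Sa}, \cite{Fl}. The balls in \cite{Ma1} are taken in higher Sobolev norms, but by elliptic bootstrapping they isolate the same sets. \epf

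In particular we may move a bounded self-adjoint operator on spinors from $c$ to $\ell$. Such operators form a convex set, so the resulting identifications of indices are transitive.

\subsection{Transition maps}

A \emph{transition} from $c_0$ to $c_1$ is a term $c(t,\cdot)$, Lipschitz in $t$, equal to $c_0$ for $t\ll0$ and to $c_1$ for $t\gg0$. We require that both ends are isolated and that the bounded solutions are uniformly bounded. Add a variable $\tau\in[-\frac14,\frac54]$ with $\dot\tau=\tau(1-\tau)$, and put $t=\log(\tau/(1-\tau))$. The resulting system has an attractor--repeller sequence
$$I(c_1)\to I\to\Sigma I(c_0)\to\Sigma I(c_1),$$
and hence a map $I(c_0)\to I(c_1)$. By Lemma \ref{index}, this map is invariant under homotopies of transitions with uniform bounds. It is also unchanged if we use another vector field with one repelling and one attracting zero. A constant transition gives $\pm1$.

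\begin{Lem}\label{compose}
Suppose that the concatenations of two transitions, with a pause of any length, are transitions with uniform bounds. Then they induce the composite map, up to sign.
\end{Lem}

\pf Let $c'$ be constant for $t\ge0$, and $c''$ for $t\le0$. On the square with two such variables $\tau_1,\tau_2$, use $c'(\max(t_1,t_2))$ for $t_2\le0$ and $c''(t_2)$ for $t_2\ge0$. Every interior orbit follows a concatenation, so the system is isolated. Two consecutive edges carry $c'$ and $c''$. The other two carry a concatenation and a constant transition. Filter by the attracting corner, the two saddles and the repelling corner. The composite of the two connecting maps of this filtration is zero, which is the claim. \epf

\section{The equations on the knot complement}

Fix $R>1+\frac14\max|\scal|$ and a cutoff function $\beta\ge0$, supported in $M_1$, with $\beta\le1$ and $\beta=1$ on $M$. We replace the quadratic term of the Seiberg--Witten equations by
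$$\sigma(\phi)=\frac{\beta\,q(\phi)}{1+|\phi|^2/R}.$$
Thus $|\sigma|\le R$, and the connection can be estimated without knowing the spinor. The constants $C,c>0$ below are independent of $T$, which is large.

\subsection{The connection}

Let $\Pi$ be the $L^2$ projection onto the 1-forms on $M_T$ orthogonal to the exact forms. On its image consider $\ell_0=*d$. The domain consists of the $L^2_1$ forms whose restriction to the boundary is closed and has a mean with $x=0$. The operator is symmetric by Stokes' theorem. It is bijective, because $H^2(M,\R)=0$ and $H^1(M,\R)$ is spanned by $e$. Hence it is self-adjoint.

Let $\xi(t)$ be a real function, and consider the bounded solution of
\begin{equation}\label{conn}
\dot a+\ell_0a+\Pi(\sigma+\dot\xi e)=0,\qquad df=(1-\Pi)(\sigma+\dot\xi e),\qquad\textstyle\int_Mf=0 .
\end{equation}
Then $b=a+\xi e$ satisfies $\dot b+*db-df=-\sigma$. For $s\ge1$, the mean of $b$ over the torus is a form $z(t,s)$, holomorphic in $t+is$, and the mean of $f$ is independent of $s$. We have $z(t,T)=\xi(t)+iy(t)$, which defines $y(t)$. This $y$ is a continuous linear function of $a\in L^2_{3/4}$.

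Let $\hat b,\hat f$ be obtained from $b,f$ by cutting off the non-constant Fourier modes over $T/2\le s\le T/2+1$. Put
$$\err=\partial_t\hat b+*d\hat b-d\hat f+\sigma .$$
For a line $L$ of slope $\nu\ne0$ we also write $L(\xi)=\nu(\xi-\xi_0)$ for its height at $\xi$.

\begin{Lem}\label{linear}
Let $\sigma(t)$ be supported in $M_1$ with $|\sigma|\le R$, and let $r=\sup|\dot\xi|$.

(a) We have $\|\err(t)\|_{L^2}\le Ce^{-cT}(1+r)$.

(b) We have $|y|\le g_0+CT^{3/2}r$, with $g_0$ independent of $T$.

(c) If $\xi$ is constant, then $|\partial_tz|\le CT^{-1/2}$ for $s\ge T-1$.

(d) Suppose that $\xi$ is bounded and $\dot\xi=\kappa(L(\xi)-y)$, with $0<\kappa\le1$. Then $|z(t,T)|+r\le CT^{3/2}$, uniformly in $\kappa$. If $\kappa=1$, the bound in (c) holds. Here $C$ depends on $L$.
\end{Lem}

\pf We first show that a form $a$ in the domain of $\ell_0$, with mean $z(s)$, satisfies
\begin{equation}\label{gap}
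|z(s)|\le C\sqrt T\,\|da\|,\qquad\|a\|\le CT\|da\| .
\end{equation}
Stokes' theorem gives
\begin{equation}\label{stokes}
4\pi^2\,\mathrm{Im}\,z(s)=-\la*da,e\ra_{M_s}.
\end{equation}
Also $\mathrm{Re}\,z(T)=0$, and $z'$ is, up to rotation, the tangential mean of $*da$. This proves the first inequality. Making the tangential part of $a$ coclosed on each torus, we find a function $\chi_0$ on the neck with $\|a-z-d\chi_0\|\le C\|da\|$. Hodge theory on $M_1$ gives $\chi_1$ with $\|a-d\chi_1\|_{M_1}\le C(\|da\|+|z(0)|)$. Patch these functions on $T^2\times[0,1]$. Since $a$ is orthogonal to the exact forms, the second inequality follows.

Gaffney's inequality is uniform in $T$. So (\ref{green}) bounds the solution of (\ref{conn}), in $L^2$ and in $L^2_{3/4}$ of the last unit segment, by $CT\sup\|\sigma+\dot\xi e\|$. Note that $\|e\|\le C\sqrt T$.

(a) Write $a^\perp,f^\perp$ for the non-constant modes. The function $f^\perp$ is harmonic for $s\ge1$, so it decays exponentially away from both ends of $[1,T]$. The operator $(a,f)\mapsto(*da+df,d^*a)$ has a spectral gap on the non-constant modes over $T^2\times\R$. Let $\omega(s)$ be $e^{-c|s-T/2|}$, cut off near $s=1$ and $s=T$. Apply (\ref{green}) to $(\omega a^\perp,0)$. For small $c$ the terms of size $c\,\omega a^\perp$ are absorbed, and
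$$\sup\|\omega a^\perp\|\le Ce^{-cT/2}\sup(\|a\|+\|df\|).$$
The error involves only $a^\perp$ and $f^\perp$ on $[T/2,T/2+1]$, without derivatives. This proves (a), after decreasing $c$.

(b) The source $\dot\xi e$ contributes at most $CT^{3/2}r$, so by linearity we may take $\xi$ constant. Then $\mathrm{Im}\,z$ is bounded and harmonic on $\R\times[2,T]$, with zero normal derivative at $s=T$. Hence $y$ is the convolution of $\mathrm{Im}\,z(\cdot,2)$ with $k(t)=\frac1{2l}\,\mathrm{sech}\frac{\pi t}{2l}$, where $l=T-2$. We have $\int k=1$ and $\int|k'|=1/l$. By (\ref{stokes}),
$$4\pi^2\,\mathrm{Im}\,z(t,2)=\la\sigma-df,e\ra_{M_2}+\tfrac d{dt}\la a,e\ra_{M_2}.$$
Since $\|df\|\le\|\sigma\|$ and $\|a\|\le CT$, integration by parts gives (b).

(c) The bound $\|a\|\le CT$ and the mean value inequality give $|z-\xi|\le C\sqrt T$ for $T/4\le s\le3T/4$. Reflect $z-\xi$ across $s=T$, where its real part vanishes. By the maximum principle the bound holds for $T/2\le s\le3T/2$. Cauchy's estimate gives (c).

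(d) A bounded solution has $\sup|L(\xi)|\le\sup|y|$, so $r\le2\kappa\sup|y|$. For $\kappa\le cT^{-3/2}$, part (b) then gives $|y|\le2g_0$.

For larger $\kappa$ put $\xi'=\xi-\xi_0$ and $\tilde a=a+\xi'\Pi e$. The pair $(\tilde a,\xi')$ obeys a linear equation with source $-\Pi\sigma$ and operator
$$\ell_\kappa(\tilde a,\xi')=(*d\tilde a,\ \kappa(y-\nu\xi')).$$
By Stokes' theorem, $\ell_\kappa$ is symmetric for the norm $(\|\tilde a\|^2+4\pi^2\xi'^2/\kappa)^{1/2}$. It is bijective, and (\ref{gap}) gives $\|\ell_\kappa^{-1}\|\le C(T+1/\kappa)$. Now (\ref{green}) yields the first claim.

If $\kappa=1$, then $\|\tilde a\|\le CT$. The holomorphic function $G=\partial_tz-(\nu+i)(z-\xi_0)$ has real part zero at $s=T$. The argument for (c) gives $|\partial_tG|\le CT^{-1/2}$ for $s\ge T-1$. The bounded function $w=\partial_tz$ solves $\partial_tw-(\nu+i)w=\partial_tG$, so $|w|\le\sup|\partial_tG|/|\nu|$. \epf

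We put $g=g_0+1$. This constant depends only on $M$ and its metric.

\subsection{The spinor}

For $\theta\in\R$, let $E_\theta\subset\C^2$ be the $+1$ eigenspace of $\rho_2\cos\theta-\rho_1\sin\theta$. We assign a \emph{phase} $\theta_p\in\R$ to each $p\in P$, and consider
\begin{equation}\label{spinor}
\dot\phi+i\hat f\phi+D_{\hat b}\phi=0,\qquad\phi_p(T)\in E_{\theta_p}.
\end{equation}
Fix $\varrho\ge g$ such that no $p$ has $|y_p|=\varrho$, and call $|y|\le\varrho$ the \emph{window}. The \emph{standard} phase $\theta^0_p$ is $\pi/2$ below the window and $3\pi/2$ above it. In the window it is $0$ for $x_p<0$ and $\pi$ for $x_p>0$. All phases will be standard outside the window, and standard for all but finitely many $p$.

By (\ref{mode}), integration by parts in $\|D_{\hat b}\phi\|^2$ produces the boundary term
\begin{equation}\label{bdry}
\sum_p\la(\rho_2(x-x_p)-\rho_1(y-y_p))\phi_p,\phi_p\ra\big|_{s=T}.
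\end{equation}
For standard phases and $z=0$ it is non-negative, which gives the $L^2_1$ estimate. The boundary condition is self-adjoint on each mode, since $\rho_3$ is off-diagonal with respect to $E_\theta\oplus E_\theta^\perp$. Approximating by finite sums of modes near the boundary shows that $D$ is self-adjoint with domain in $L^2_1$.

Other phases are reduced to the standard ones by the unitary operator which acts on the mode $p$ as $\exp(\frac i2\chi(s)(\theta_p-\theta_p^0)\rho_3)$. Here $\chi=0$ for $s\le T-\frac12$, and $\chi(T)=1$. Conjugation changes $D$ by a bounded operator. Therefore (\ref{conn}) and (\ref{spinor}), with $\sigma=\sigma(\phi)$, form a system, even when finitely many phases depend on $\xi$ or on time.

Define the \emph{margin} of $p$ to be
$$\m_p=(\xi-x_p)\cos\theta_p+(y-y_p)\sin\theta_p-\tfrac12\dot\theta_p .$$

\begin{Lem}\label{convex}
Along a bounded solution, $N=\|\phi\|^2$ satisfies
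$$\tfrac12\ddot N=\|D_{\hat b}\phi\|^2+\|\nabla_{\hat b}\phi\|^2+\int\big(\tfrac14\scal|\phi|^2+\la\sigma-\err,q(\phi)\ra\big)+\sum_p\m_p|\phi_p(T)|^2 .$$
\end{Lem}

\pf We have $\dot N=-2Q$ with $Q=\la D_{\hat b}\phi,\phi\ra$. The regularity stated after (\ref{green}) suffices to differentiate $Q$. Modulo $E_{\theta_p}$, the boundary value of $\dot\phi_p$ is $\frac i2\dot\theta_p\rho_3\phi_p$. Multiplication by $\hat f$ preserves the boundary condition, since $\hat f$ is constant there. Green's formula gives
$$\dot Q=-2\|D_{\hat b}\phi\|^2+\int\la\partial_t\hat b-d\hat f,q(\phi)\ra+\tfrac12\sum_p\dot\theta_p|\phi_p(T)|^2 .$$
Now expand one copy of $\|D_{\hat b}\phi\|^2$ by (\ref{weitz}) and (\ref{bdry}). \epf

\begin{Pro}\label{bound}
There is $\epsilon=cT^{-2}$ with the following property. Consider bounded solutions for which $\xi$, $\theta$ and their time derivatives are uniformly bounded, $\|\err\|_{L^2}\le\epsilon$, and $\m_p\ge-\epsilon$ for all $p$. Then they are uniformly bounded in $\mathcal X$.
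\end{Pro}

\pf By the choice of $R$, the function $\frac14\scal|\phi|^2+\la\sigma,q(\phi)\ra$ is at least $|\phi|^2-C$ on $M$, and non-negative elsewhere. The inequalities of Kato, Poincar\'e and Sobolev, and the trace inequality, give
$$\|\phi\|^2+\|\phi\|^2_{L^4}+\|\phi\|^2_{L^2(\partial M_T)}\le CT^2\big(\|\nabla_{\hat b}\phi\|^2+\|\phi\|^2_{L^2(M)}\big).$$
So Lemma \ref{convex} gives $\ddot N\ge cT^{-2}N-C$. As $N$ is bounded on $\R$, we get $N\le CT^2$.

The fields $\hat b,\hat f$ are uniformly bounded in $L^4$. By (\ref{green}), $\sup\|\phi\|_{L^2_{7/8}}$ is at most a constant times $\sup\|\phi\|_{L^2_{3/4}}$. Interpolation with the $L^2$ bound finishes the proof. \epf

By Lemma \ref{linear}(a), the condition on $\err$ holds for large $T$ whenever $|\dot\xi|\le T^2$. This will always be the case.

\section{Removing the solid torus}

We compare the equations above with the flow on a closed manifold. We first show how to cut the domain of the spinor along a torus.

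\begin{Lem}\label{cut}
Suppose that the connection is $T^2$-invariant near a torus $s=s_0$. Let $\theta$ be constant phases whose margins, computed with $z(t,s_0)$, are non-negative. In the splitting $E_{\theta_p}\oplus E_{\theta_p}^\perp$, require the boundary values of $\phi_p$ from the left and from the right to have the form
$$(\alpha_p,\tau\beta_p)\quad\text{and}\quad(\tau\alpha_p,\beta_p),\qquad0\le\tau\le1 .$$
This gives a family of self-adjoint operators. It is uncut at $\tau=1$, and decoupled at $\tau=0$, where the left side has phases $\theta$. The identity of Lemma \ref{convex} holds throughout, with an additional non-negative term.
\end{Lem}

\pf The terms (\ref{bdry}) from the two sides have opposite signs. Their off-diagonal parts cancel, and so do the terms involving $\rho_3$ in Green's formula. What remains is $(1-\tau^2)\sum\m_p(|\alpha_p|^2+|\beta_p|^2)\ge0$. Self-adjointness and a uniform $L^2_1$ estimate follow as before. The domains vary continuously as closed subspaces of $L^2_1$, so the resolvents vary continuously in norm. \epf

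Let $L$ be an $\alpha$-line, where $\alpha=\mu$ or $\nu(\alpha)\ne0$. If $L$ is the line $x=j$, put $\xi\equiv j$ and $\xi_0=j$. Otherwise impose $\dot\xi=L(\xi)-y$. Choose an interval $Z$ and $\varrho$ so that the box $Z\times[-\varrho,\varrho]$ contains, in its interior, $0$, $\xi_0$ and all the values of $z(t,T)$ allowed by Lemma \ref{linear}. For $p$ in this box, let $e^{i\theta_p}$ be the direction of the perpendicular from $p$ to $L$. Let the other phases be standard.

\begin{Pro}\label{closed}
For $T$ large, depending only on $M$ and $L$, this system is isolated. Its index is $\SWF(Y_\alpha,\s_L)$, up to real and complex suspension.
\end{Pro}

\pf Write $Y_\alpha=M_T\cup\mathcal N$. Take the solid torus $\mathcal N$ to be the quotient of $D^2\times\R$ by a screw motion, where $D^2$ is rotationally symmetric, non-negatively curved, and cylindrical near its boundary. This can be done with the given flat torus as boundary. Then $\scal\ge0$ on $\mathcal N$, and $\scal>0$ near the core. Hence
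\begin{equation}\label{cap}
\|\nabla\phi\|^2_{\mathcal N}+\tfrac14\int_{\mathcal N}\scal|\phi|^2\ge c\|\phi\|^2_{\mathcal N}
\end{equation}
for every connection. As base connection we use the flat extension of $\xi_0e$.

\emph{Step 1: the quadratic term.} The flow of \cite{Ma1} is
$$\dot a_1+*da_1+\Pi\sigma=0,\qquad\dot\phi+if_1\phi+D_{a_1}\phi=0,\qquad df_1=(1-\Pi)\sigma,$$
with $\sigma=q(\phi)$, where now $\Pi$ refers to $Y_\alpha$. Replace $\sigma$ by $w_\tau q(\phi)$, with
$$w_\tau=(1-\tau+\tau\beta)/(1+\tau|\phi|^2/R).$$
Trajectories are smooth by elliptic regularity. The four-dimensional Weitzenb\"ock formula gives
$$(\partial_t^2-d^*d)|\phi|^2\ge2\big(\tfrac14\scal+w_\tau|\phi|^2\big)|\phi|^2 .$$
The bracket is non-negative off $M$. It is positive on $M$ once $|\phi|^2$ exceeds a constant $k$ independent of $\tau$. Thus $(|\phi|^2-k)_+$ is bounded and subharmonic on $\R\times Y_\alpha$. It is therefore constant, and positivity on $M$ forces it to vanish. So the sources are uniformly bounded, and (\ref{green}) shows that the family is isolated. At $\tau=1$ we have $\sigma=\sigma(\phi)$.

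\emph{Step 2: the connection.} Adjoin the variables $(a,\xi)$ of (\ref{conn}), driven by the same $\sigma(\phi)$. For the moment they do not enter the other equations. Scaling their source to zero shows that they only suspend the index by a real sphere.

Choose a real linear map $z\mapsto e_{\mathcal N}(z)$ to 1-forms on $\mathcal N$, equal to $z$ near the boundary and closed when $z$ is parallel to $L$. Extend $\hat b-\xi_0e$ over $\mathcal N$ by $e_{\mathcal N}(z(t,T)-\xi_0)$, and extend $\hat f$ by a constant. By Lemma \ref{linear}(c) and (d), both $\partial_tz(t,T)$ and the distance from $z(t,T)$ to $L$ are $O(T^{-1/2})$. So the error on $\mathcal N$ is pointwise $O(T^{-1/2})$.

Now couple the spinor to the convex combination
$$(1-\tau)(a_1,f_1)+\tau(\hat b-\xi_0e,\hat f).$$
Both pairs solve the curvature equation with the same source. Hence the combination solves it too, with error $\tau\,\err$. On $\mathcal N$ the error is absorbed by (\ref{cap}), and on $M_T$ we argue as in Proposition \ref{bound}. The family is isolated. At $\tau=1$ the variable $a_1$ no longer enters the other equations, and we remove it by scaling its source to zero.

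\emph{Step 3: the spinor.} Apply Lemma \ref{cut} at $s=T$, with the phases chosen above. For $p$ in the box, the margin is positive, because $L$ has positive distance from $P$ and $z(t,T)$ is close to $L$. For the other $p$ it is non-negative, because $z(t,T)$ lies in the box. The estimates of Step 2 apply to the two sides separately, so the family is isolated.

At $\tau=0$ the spinor on $\mathcal N$ does not enter the other equations. Deform its connection linearly to the flat one. The margins stay non-negative, and by (\ref{cap}) this spinor vanishes on all trajectories. It then contributes a complex sphere, and what remains is the stated system. \epf

\section{The maps $v$, $h$, $V$ and $W$}

Fix $T$ so large that Proposition \ref{closed} holds for the $\mu$-lines, and fix $\varrho$. By Lemma \ref{linear}(b), there is $0<\delta\le1$ such that $|\dot\xi|\le\delta$ implies $|y|\le g$. In this section $\xi$ and $\theta$ are prescribed functions of time.

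\subsection{Paths of phases}

\begin{Def}
A \emph{path} is a smooth family $(\xi(t),\theta(t))$, constant for large $|t|$, such that $|\dot\xi|\le\delta$ and $\m_p>-\epsilon$ for all $p$, all $t$ and all $|y|\le g$. A \emph{state} is a constant path.
\end{Def}

By Proposition \ref{bound}, a state has an index and a path is a transition. The fixed point spectrum of each index is $S^0$, on which the map of a path is $\pm1$. We choose the sign to be $+1$. Then concatenation corresponds to composition, by Lemma \ref{compose}.

Two states which have the same $\xi$, and in which the phases of the second are no larger than those of the first, are joined by a path. Indeed, we lower the phases so quickly that $-\frac12\dot\theta_p$ dominates the rest of the margin, except very near the initial and final values.

\begin{Lem}\label{thin}
Two paths with the same ends and the same function $\xi(t)$ induce the same map.
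\end{Lem}

\pf For each $p$ the margin condition has the form $\dot\theta_p<G_p(t,\theta_p)$, with $G_p$ bounded and continuous. This condition is preserved by taking the minimum or the maximum of two functions. It holds for $t\mapsto k(r-t)$ when $k$ is large. Given $\theta_p$ and $\theta_p'$, the functions
$$\min\big(\theta_p,\max(\theta'_p,k(r-t))\big),\qquad r\in\R,$$
therefore join $\theta_p$ to $\min(\theta_p,\theta_p')$ with fixed ends. The inequality holds with uniform room, so they can be mollified. The same applies to $\theta'_p$, and only finitely many $p$ are involved. \epf

Moving $\xi$ through states with fixed phases gives an equivalence, since the motion can be reversed. The equivalence is independent of the parametrization. Likewise, if all the intermediate values of a changing phase give states, we may reverse the change slowly. By Lemma \ref{thin} it also gives an equivalence.

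There are two symmetries. We may add $2\pi$ to a phase in the window, and we may translate $\xi$ and $P$ by $d$, using a gauge transformation. Each takes (\ref{spinor}) to an isomorphic equation. On the domain with standard phases, each amounts to a unitary change of variables together with moving a bounded operator between $\ell$ and $c$. So the group which they generate acts by equivalences $\approx$ on the indices, compatibly with composition and with the maps of paths. It acts freely on states, and we use it to identify the indices of the states in one orbit.

\subsection{The relations}

For $j\in\Z$, let $B_j$ be the index of the state with $\xi=j$ whose phases in the window are $0$ for $x_p<j$ and $\pi$ for $x_p>j$. By Proposition \ref{closed} and comparison of fixed points,
$$B_j\approx\SWF(Y,\s_{\{x=j\}}).$$

\begin{Lem}\label{euler}
At the state defining $B_j$, lowering one phase in the window by $2\pi$ induces $U:B_j\to\Sigma^\C B_j$.
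\end{Lem}

\pf By Lemma \ref{linear}(c), we have $|\mathrm{Re}\,z-j|\le\frac14$ and $|\mathrm{Im}\,z|\le g$ on the segment $T-1\le s\le T$. So we may apply Lemma \ref{cut} at $s=T-1$, with the phases of $B_j$. On the segment $|z-p|\ge\frac14$ for every $p$, hence $\|\nabla\phi\|^2\ge\|\partial_s\phi\|^2+\frac1{16}\|\phi\|^2$ there. This absorbs the boundary term at $s=T$, and we obtain a homotopy of transitions. After the cut, deform $z$ on the segment linearly to $j$, and $\hat f$ to $0$. The same estimate applies.

The transition is now the product of a constant one with a linear one on the segment. The latter induces a map of complex spheres which is the identity on fixed points. Their dimensions differ by the spectral flow. On the mode $p$, the solutions of $D\phi=0$ satisfying the left boundary condition form a line. At $s=T$ this line equals $E_\theta$ for exactly one $\theta$ modulo $2\pi$. The derivative of the eigenvalue in $\theta$ is $\frac12|\phi_p(T)|^2>0$, as in Lemma \ref{convex}. Thus exactly one eigenvalue becomes negative, and we have a map $S^0\to S^\C$. By the tom Dieck splitting, such a map is determined by its degree on fixed points. So it is $U$. \epf

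Let $\gamma$ be a gap meeting the window, on the column $x=j+\frac12$. Write $B_\gamma^-=B_j$ and $B^+_\gamma=B_{j+1}$. Let $A_\gamma$ be the index of the state with $\xi=j+\frac12$ whose phases in the window are as follows. On this column they are $2\pi$ above $\gamma$ and $\pi$ below it. On the other columns they are those of $B_j$. We define four maps by paths, followed by the identifications above.
\begin{itemize}
\item $v_\gamma:A_\gamma\to B^-_\gamma$ lowers by $\pi$ the phases of the window above $\gamma$, and then moves $\xi$ to $j$.
\item $h_\gamma:A_\gamma\to B^+_\gamma$ lowers by $\pi$ those below $\gamma$, and then moves $\xi$ to $j+1$.
\item $V_\gamma:A_\gamma\to A_{\gamma+1}$ lowers by $\pi$ the phase just above $\gamma$.
\item $W_\gamma:A_\gamma\to A_{\gamma-1}$ lowers by $\pi$ the phase just below $\gamma$.
\end{itemize}
Let $\gamma_+$ and $\gamma_-$ be the top and bottom gaps meeting the window. We extend the definitions to the other gaps. For $k\ge1$ put
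\begin{align*}
A_{\gamma_++k}&=A_{\gamma_+},& v_{\gamma_++k}&=v_{\gamma_+},& h_{\gamma_++k}&=U^kh_{\gamma_+},& V_{\gamma_++k-1}&=1,& W_{\gamma_++k}&=U,\\
A_{\gamma_--k}&=A_{\gamma_-},& v_{\gamma_--k}&=U^kv_{\gamma_-},& h_{\gamma_--k}&=h_{\gamma_-},& V_{\gamma_--k}&=U,& W_{\gamma_--k+1}&=1.
\end{align*}
All these data depend only on the class of $\gamma$ in $\Gamma$. Fix the suspensions of the $B_j$, and suspend $A_\gamma$ so that $v_\gamma$ has degree zero. Let $\eta(\gamma)$ be the degree of $h_\gamma$.

\begin{Pro}\label{rel}
We have
$$v_{\gamma+1}V_\gamma=v_\gamma,\qquad v_{\gamma-1}W_\gamma=Uv_\gamma,\qquad h_{\gamma+1}V_\gamma=Uh_\gamma,\qquad h_{\gamma-1}W_\gamma=h_\gamma .$$
In particular $V$ has degree $0$, $W$ has degree $1$, and $\eta(\gamma+1)=\eta(\gamma)+1$. If $\gamma$ lies above $y=g$, then $v_\gamma$ is an equivalence. If it lies below $y=-g$, then $h_\gamma$ is an equivalence.
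\end{Pro}

\pf Outside the window the relations hold by definition. Inside it, the first and last compare paths with the same ends, so they follow from Lemma \ref{thin}. In the other two, one phase is lowered by an additional $2\pi$. By Lemma \ref{thin} this can be postponed until $\xi$ has stopped, and Lemma \ref{euler} applies.

If $\xi=x_p$ and $y_p>g$, every $\theta_p\in[\pi,2\pi]$ has non-negative margin when held constant. So lowering it is an equivalence. The same holds for $y_p<-g$ and $\theta_p\in[0,\pi]$. \epf

\section{The surgery formula}

\begin{The}\label{cone}
Given a finite set of slopes, choose $T$ and then $\varrho$ large. Let $\alpha$ be one of the slopes, with $\nu(\alpha)\ne0$, and let $L$ be an $\alpha$-line. Let $\gamma_1,\dots,\gamma_n$, $n\ge1$, be consecutive gaps met by $L$, from left to right. Assume that the omitted gaps on one side lie above $y=g$, and those on the other side lie below $y=-g$. Put $A_i=A_{\gamma_i}$ and $B_i=B^+_{\gamma_i}=B^-_{\gamma_{i+1}}$. Suspend them so that $v:A_i\to B_{i-1}$ and $h:A_i\to B_i$ have degree zero. Then, up to $\approx$, the spectrum $\SWF(Y_\alpha,\s_L)$ fits into the cofibre sequence (\ref{pos}) if $\nu(\alpha)>0$, and (\ref{neg}) if $\nu(\alpha)<0$.

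Let the set contain a framing $\lambda$ with $\nu(\lambda)>2g+1$. If $\gamma$ meets $|y|\le g$, then $A_\gamma\approx\SWF(Y_\lambda,\s_{L'})$, where $L'$ is the $\lambda$-line through $\gamma$. Otherwise $A_\gamma\approx B_\gamma^-$ or $A_\gamma\approx B_\gamma^+$.
\end{The}

\pf Modulo translation there are finitely many lines. Choose $T$ so that Proposition \ref{closed} holds for all of them, and so that $CT^{-1/2}$ is smaller than their vertical distance from $P$. For each line choose $Z=[\xi_-,\xi_+]$ as in that proposition, for all $\kappa\in(0,1]$ at once, with $|L(\xi_\pm)|>g$. Arrange that $\xi_\pm\in\frac14+\frac12\Z$ and that $-\sin2\pi\xi_\pm$ has the sign of $L(\xi_\pm)$. Then choose one $\varrho$ for all the lines, with $\varrho>1+\sup_Z|L|$.

We deform the system of Proposition \ref{closed}. Only the phases in the box $Z\times[-\varrho,\varrho]$ will change. The others have non-negative margin throughout.

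\emph{Step 1: slowing down the holonomy.} Let $\dot\xi=F=\kappa(L(\xi)-y)$. Put $\nu=\nu(\alpha)$, $\sinh c_0=-\nu$, $u=\xi-x_p$ and $d_p=L(x_p)-y_p$. For $\omega\ge0$ define
\begin{equation}\label{profile}
\cos\theta_p=\tanh(2\omega u\pm c_0),\qquad\sin\theta_p=\pm\,\mathrm{sech}(2\omega u\pm c_0),
\end{equation}
where $\pm$ is the sign of $d_p$. We take $\theta_p\in(0,\pi)$ if $p$ is below $L$, and $\theta_p\in(\pi,2\pi)$ if it is above. At $\omega=0$ these are the phases of Proposition \ref{closed}. We have $d\theta_p/d\xi=-2\omega\sin\theta_p$, and so
\begin{equation}\label{key}
\m_p=u(\cot\theta_p+\nu)\sin\theta_p+d_p\sin\theta_p+(1-\omega\kappa)(y-L(\xi))\sin\theta_p .
\end{equation}
Since $\cot\theta_p+\nu=\sinh(c_0\pm2\omega u)-\sinh c_0$, the first term is non-negative. The second is $|d_p\sin\theta_p|$.

Keep $\kappa=1$ and increase $\omega$ from $0$ to $1$. By Lemma \ref{linear}(d), $|y-L(\xi)|=|\dot\xi|<|d_p|$, so $\m_p\ge0$. Next decrease $\kappa$, with $\omega=1/\kappa$. The last term of (\ref{key}) vanishes, so again $\m_p\ge0$. By Lemma \ref{linear}(d) and Proposition \ref{bound}, both families are isolated.

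We stop at a very small $\kappa$. In the remaining deformations $|\dot\xi|\le C'\kappa(1+|y|)$ on $Z$, with $C'$ independent of $\kappa$. Lemma \ref{linear}(b) then gives $|y|\le g$ and $|\dot\xi|\le\delta/2$ on all trajectories.

\emph{Step 2: separating the rotations.} The argument of the hyperbolic functions in (\ref{profile}) is $2(u-o_p)/\kappa$, with $o_p=O(\kappa)$. Fix a small $\epsilon'>0$, with $4(1+|\nu|)\epsilon'<\min(\epsilon,1)$. Move $o_p$ linearly to $\epsilon'$ if $p$ is below $L$, and to $-\epsilon'$ if it is above. The equation for $d\theta_p/d\xi$ is unchanged, so
$$\m_p=u\cos\theta_p+(d_p+\nu u)\sin\theta_p\ge-(1+|\nu|)(|o_p|+\kappa).$$
Here we used that $\cos\theta_p$ has the sign of $u-o_p$, and that $|(u-o_p)\sin\theta_p|\le\kappa$.

Outside the zone $|u-o_p|\le\epsilon'/2$, the function $\theta_p$ is exponentially close to $\pi\Z$ in the $C^1$ norm as $\kappa\to0$. We make it constant there, keeping it monotone. For small $\kappa$ the margins stay above $-\epsilon/2$. Now the phases above $L$ increase from $\pi$ to $2\pi$ just to the left of their column. Those below $L$ decrease from $\pi$ to $0$ just to the right of it.

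\emph{Step 3: an autonomous equation.} Put $F_0=-k\kappa\sin2\pi\xi$. Choose $k$, independently of $\kappa$, so that $|F_0|\ge|F|$ on all the zones for $|y|\le g$. Deform $F$ linearly to $F_0$. On a zone to the left of a column, $F_0\le F$ and $d\theta_p/d\xi\ge0$. On a zone to the right, $F_0\ge F$ and $d\theta_p/d\xi\le0$. So the margins can only increase. At $\xi_\pm$ the two vector fields have the same sign, and the family is isolated.

The variable $\xi$ now evolves independently of the fields. Its attracting rest points are the integers, where the state is $B_j$, up to adding multiples of $2\pi$ to phases. Its repelling rest points are the columns, where the state is $A_\gamma$ for the gap $\gamma$ met by $L$. We obtain a cofibre sequence
\begin{equation}\label{morse}
\bigvee B_j\to I\to\bigvee\Sigma A_\gamma\to\bigvee\Sigma B_j .
\end{equation}
The last map has components only between adjacent rest points. To compute them, replace the value $\xi$ which enters the field equations by a nearby function of $\xi$ that is constant near the rest points. Each connecting orbit then becomes a path. By Lemma \ref{thin}, we may perform its rotations before $\xi$ begins to move. So the components are $\pm v_\gamma$ and $\pm h_\gamma$. The diagram is a zigzag, so the signs can be absorbed in the summands.

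If $\nu>0$, the outermost rest points in $Z$ are repelling, and the fixed point spectrum of $I$ is $S^1$. If $\nu<0$ they are attracting, and it is $S^0$. Proposition \ref{closed} therefore gives $I\approx\Sigma\,\SWF(Y_\alpha,\s_L)$ in the first case, and $I\approx\SWF(Y_\alpha,\s_L)$ in the second.

Suppose that the gap at one end of the zigzag lies outside $|y|\le g$. By Proposition \ref{rel}, the last arrow at that end is an equivalence, and its source and target may be cancelled. Thus all the permitted choices of $\gamma_1,\dots,\gamma_n$ give the same spectrum. For the line $L'$ we may take $n=1$, which identifies $A_\gamma$. \epf

\subsection{Spin structures}

Suppose that $\s_L$ is given by a spin structure. Then $L$ and $P$ are symmetric about the point $\xi_0$. This point lies on a $\mu$-line or is the midpoint of a gap. Accordingly, the spin structure on $M$ extends over $Y$ or over $Y_\lambda$, with $\lambda$ the large framing of Theorem \ref{cone}. Let $\tilde\R$ be the sign representation of $\Pin$.

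\begin{The}\label{pin}
For a symmetric choice of the gaps, there is a cofibre sequence of $\Pin$-spectra
\begin{align*}
\SWF(Y_\alpha,\s_L)\to\mathbf A\to\Sigma^{\R-\tilde\R}\mathbf B&\qquad\text{if }\nu(\alpha)>0,\\
\Sigma^{\tilde\R-\R}\mathbf A\to\mathbf B\to\SWF(Y_\alpha,\s_L)&\qquad\text{if }\nu(\alpha)<0,
\end{align*}
which restricts to (\ref{pos}) or (\ref{neg}). In $\mathbf A$ and $\mathbf B$, each pair of summands exchanged by the symmetry forms a spectrum induced from $S^1$. The one invariant summand is the $\Pin$-equivariant Floer spectrum of $Y$ or of $Y_\lambda$. Floer spectra are taken up to suspension by multiples of $\mathbb H$.
\end{The}

\pf Use the spin connection as base, and measure $z$, $p$ and $\xi$ from $\xi_0$. The element $j\in\Pin$ changes the signs of $a$, $f$ and $\xi$. On spinors it anticommutes with the $\rho_k$. It takes the mode $p$ to the mode $-p$, and $E_\theta$ to $E_{\theta+\pi}$.

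Take $Z$ symmetric. The phases (\ref{profile}) satisfy $\theta_{-p}(-\xi)=\theta_p(\xi)\pm\pi$, and the changes in Step 2 can be made symmetrically. Use the phases at the centre in place of the standard ones to fix the domain of $D$. The conjugating operators then commute with $j$, since $i\rho_3$ does. The vector fields $F$ and $F_0$ are odd. So all the families in the proofs of Proposition \ref{closed} and Theorem \ref{cone} are $\Pin$-equivariant, and Lemma \ref{index} holds for this group, with $\mathbb H$ in place of $\C$.

The real suspensions are now by multiples of $\tilde\R$, determined as before. The rest points other than the centre come in free pairs, and contribute induced spectra. For these, $\Sigma$ and $\Sigma^{\tilde\R}$ agree. If the centre is repelling, its unstable direction is $\tilde\R$. Thus (\ref{morse}) becomes $\mathbf B\to I\to\Sigma^{\tilde\R}\mathbf A$, with $I=\Sigma^{\tilde\R}\SWF$ for $\nu>0$ and $I=\SWF$ for $\nu<0$. This gives the two sequences.

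If the centre is attracting, its index is identified by the equivariant form of Proposition \ref{closed}. If it is repelling, apply the sequence to the $\lambda$-line through the centre. The part of that system away from the centre has an index induced from a trivial $S^1$-spectrum, so the central summand is the Floer spectrum of $Y_\lambda$. \epf

\section{The surgery triangle}

The \emph{Laurent sum} of spectra $X_w$, $w\in\Z$, is $\bigvee_{w<0}X_w\vee\prod_{w\ge0}X_w$. We call $w$ the \emph{weight}. A matrix of maps which do not decrease weights defines a map of Laurent sums, and these maps compose as matrices. Write $\pi$ for any of the functors $\pi_*^H$, $H\subset S^1$. Applied to a Laurent sum, it gives a group of Laurent series. Hence a complex of such maps is exact on $\pi$ whenever its weight-preserving part is.

For a rational homology sphere $Y'$, let $\bS(Y')$ be the Laurent sum of the spectra $\Sigma^{w\C}\bigvee_\s\SWF(Y',\s)$. It is unchanged by complex suspension of the summands.

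\subsection{The periodic mapping cone}

Let $\AAA$ be the Laurent sum of all the $\Sigma^{k\C}A_\gamma$, for $\gamma\in\Gamma$ and $k\in\Z$, with weights $k+\min(\eta(\gamma),0)$. Let $\BB$ be the Laurent sum of the $\Sigma^{k\C}B_\gamma^-$, with weights $k$. In each weight we take the wedge over $\Gamma$.

The maps $V$ and $W$ act on $\AAA$. On $\BB$, let $S$ be the shift $\gamma\mapsto\gamma+1$, which is the identity on each summand. The maps $v_\gamma$ give $v:\AAA\to\BB$. For a framing $\lambda$, let $\gamma'$ be the gap following $\gamma$ on its $\lambda$-line. Since $B_\gamma^+=B_{\gamma'}^-$, the maps $h_\gamma$ give $h_\lambda:\AAA\to\BB$, from the summands of $\gamma$ to those of $\gamma'$.

None of these maps decreases weights. The maps $V$ and $v$ preserve the weight exactly on the summands with $\eta\ge0$. The maps $W$ and $h_\lambda$ do so exactly on those with $\eta\le0$. A monomial $V^iW^j$ raises the weight by at least $\min(i,j)$. We have $h_{\lambda+m\mu}=S^mh_\lambda$, and Proposition \ref{rel} reads
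\begin{equation}\label{ops}
vV=Sv,\qquad vW=US^{-1}v,\qquad h_\lambda V=USh_\lambda,\qquad h_\lambda W=S^{-1}h_\lambda .
\end{equation}
Let $\bS_\lambda$ be the fibre of $v-h_\lambda$. If $\nu(\lambda)=0$, this map is block diagonal, with one block for each $\mathrm{Spin}^c$ structure on $Y_\lambda$. This is the term which replaces $Y_0$.

\begin{Lem}\label{periodic}
Let $\lambda$ belong to the set of slopes in Theorem \ref{cone}. The fibres of $v-h_\lambda$ and $v+h_\lambda$ are both equivalent to $\bS(Y_\lambda)$ if $\nu(\lambda)>0$, and to $\Sigma^{-1}\bS(Y_\lambda)$ if $\nu(\lambda)<0$.
\end{Lem}

\pf The orbits of $\gamma\mapsto\gamma'$ are the $\lambda$-lines modulo translation, that is, the $\mathrm{Spin}^c$ structures on $Y_\lambda$. The difference between $\eta(\gamma)$ and the height of $\gamma$ is bounded. So, far out along each line, one of $v_\gamma,h_\gamma$ is an equivalence preserving the weight, and the other raises the weight. Pair each such $A_\gamma$ with the target of this equivalence. The paired summands form a subcomplex of $\AAA\to\BB$ if $\nu(\lambda)>0$, and a quotient complex if $\nu(\lambda)<0$. This complex is exact on $\pi$, so removing it does not change the fibre.

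What remains consists of all the complex suspensions of the finite zigzags of Theorem \ref{cone}. Changing the weights by bounded amounts does not change a Laurent sum. We may therefore give each suspended zigzag a single weight, and the claim follows. \epf

\subsection{The cofibre sequence}

\begin{The}\label{triangle}
Let $K$ be a knot in a rational homology sphere $Y$, let $\lambda$ be any framing, and let $m\ge1$. There is a cofibre sequence of $S^1$-spectra
$$\bS_\lambda\to\bS_{\lambda+m\mu}\to\bS(Y)^{\vee m}\to\Sigma\,\bS_\lambda .$$
For each of the two framings $\lambda'$, the term $\bS_{\lambda'}$ is $\bS(Y_{\lambda'})$ if $\nu(\lambda')>0$, and $\Sigma^{-1}\bS(Y_{\lambda'})$ if $\nu(\lambda')<0$.
\end{The}

\pf Include both framings in the set of slopes. Write $h=h_\lambda$, or $h=-h_\lambda$ if $\nu(\lambda+m\mu)=0$. By Lemma \ref{periodic}, the first two terms are the fibres of $v-h$ and $v+S^mh$. Define
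$$\Theta_A=\sum_{k\in\Z}(-1)^kV^{mk(k+1)/2}W^{mk(k-1)/2},\qquad
\Theta_B=\sum_{k\in\Z}(-1)^kS^{mk}U^{mk(k-1)/2}.$$
Only finitely many terms raise the weight by a given amount, so these are self-maps of $\AAA$ and $\BB$. By (\ref{ops}), $v\Theta_A=\Theta_Bv$, and
$$S^mh\,\Theta_A=\sum_k(-1)^kS^{m(k+1)}U^{mk(k+1)/2}h=-\Theta_Bh .$$
Hence $(v+S^mh)\Theta_A=\Theta_B(v-h)$. The $3\times3$ lemma gives a map $\Phi:\bS_\lambda\to\bS_{\lambda+m\mu}$ and a cofibre sequence
\begin{equation}\label{three}
\mathrm{Cone}(\Phi)\to\mathrm{Cone}(\Theta_A)\to\mathrm{Cone}(\Theta_B).
\end{equation}

Let $\BB'$ be defined like $\BB$, with $\Gamma/m\Z$ in place of $\Gamma$, so that $\BB'\simeq\bS(Y)^{\vee m}$. Let $J:\BB\to\BB'$ be the map which sums over the orbits of $S^m$. The terms $k$ and $1-k$ cancel in $J\Theta_B$. Thus $J\Theta_B=0$, and so $Jv\Theta_A=Jh\Theta_A=0$. We claim that the sequences
\begin{gather*}
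0\to\pi\BB\xrightarrow{\ \Theta_B\ }\pi\BB\xrightarrow{\ J\ }\pi\BB'\to0,\\
0\to\pi\AAA\xrightarrow{\ \Theta_A\ }\pi\AAA\xrightarrow{\ (Jv,Jh)\ }\pi\BB'\oplus\pi\BB'\to0
\end{gather*}
are exact. It suffices to check their weight-preserving parts. For $\Theta_B$ this part is $1-S^m$, and the claim is clear.

For $\Theta_A$ it is $1-\bar V^m-\bar W^m$, where $\bar V$ is the restriction of $V$ to $\eta\ge0$ and $\bar W$ is the restriction of $W$ to $\eta\le0$. This map is injective, as we see from a non-zero component with least $|\eta|$. Fix a class in $\Gamma/m\Z$. The relations eliminate the summand with $\eta=0$, if there is one. So the cokernel is the sum of the direct limit under $V^m$ of the summands with $\eta>0$, and the direct limit under $W^m$ of those with $\eta<0$. By Proposition \ref{rel}, $v$ identifies the first limit with the homotopy of $B_\gamma^-$, and $h$ identifies the second with that of $B_\gamma^+$. Since $\gamma\mapsto\gamma'$ permutes $\Gamma/m\Z$, the claim follows.

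The second map in (\ref{three}) is induced on $\pi$ by $v+S^mh$. It is therefore the sum $\pi\BB'\oplus\pi\BB'\to\pi\BB'$, and $\pi\,\mathrm{Cone}(\Phi)$ is the antidiagonal. Since $Jv\Theta_A=0$, the map $Jv$ extends over $\mathrm{Cone}(\Theta_A)$, and the extension induces the first projection on $\pi$. The composite
$$\mathrm{Cone}(\Phi)\to\mathrm{Cone}(\Theta_A)\to\BB'$$
is thus an isomorphism on $\pi_*^H$ for every $H$. Hence it is an equivalence. \epf

\begin{Cor}
Suppose that $Y_\lambda$ and $Y_{\lambda+m\mu}$ are rational homology spheres. Let $E$ be any non-equivariant homology theory, or the Borel theory of one. Write $E(Y')$ for the $\Z/2$-graded group $\bigoplus_{\s,k}\tilde E_k(\SWF(Y',\s))$. Then there is an exact triangle
$$\cdots\to E(Y_\lambda)\to E(Y_{\lambda+m\mu})\to E(Y)^{\oplus m}\to E(Y_\lambda)\to\cdots,$$
provided, in the Borel case, that $E$ is complex oriented.
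\end{Cor}

\pf The connectivity of $\Sigma^{w\C}\SWF$ tends to infinity with $w$. So the map from the wedge of these spectra to $\bS$ is an equivalence of underlying spectra. In the theories considered, $\Sigma^\C$ shifts degrees by two. Now apply Theorem \ref{triangle}. \epf

For integral Borel homology, these groups are the monopole Floer groups, by \cite{LM}.

\end{document}
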